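# Plane domains on which affine maps are uniquely extremal: a geometric characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the closed sets $E\subset\mathbb C$ for which affine maps are uniquely extremal quasiconformal maps of the domain $\mathbb C\setminus E$. The condition is the vanishing of a discrete modulus defined through truncated logarithmic energies of $E$. For discrete $E$ this answers the uniqueness part of a problem of Reich and Strebel. It also gives the sharp form of the Luo–Marković theorem on sets with bounded gaps: a bound $\operatorname{dist}(z,E)\le h(|z|)$, with $h\ge1$ nondecreasing, forces unique extremality exactly when $\int^\infty dr/(r\,h(r)^2\log r)=\infty$.

## 1. Introduction

Throughout, $E\subset\mathbb C$ is closed and has at least two points, $M=\mathbb C\setminus E$ is a domain, and $\delta(z)=\operatorname{dist}(z,E)$. We say that $M$ has **property (U)** if a non-conformal, sense-preserving affine map is uniquely extremal in its Teichmüller class on $M$. This does not depend on the affine map (see §2).

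### Previous results

Reich and Strebel [RS2] asked for a characterization of the discrete sets $E$ for which affine maps are extremal, or uniquely extremal, on $\mathbb C\setminus E$. They characterized extremality. On uniqueness, the following was known.

- Božin, Lakic, Marković and Mateljević [BLMM] gave a general analytic criterion in terms of integrable holomorphic functions.
- Marković [Ma] proved (U) for $E=\mathbb Z+i\mathbb Z$.
- Luo and Marković [LM] obtained (U) for every discrete $E$ with $\sup\delta<\infty$. This is the strongest earlier result on discrete sets that I know.
- Special simply connected domains were treated classically. For $\alpha>1$, the region $\{x>|y|^\alpha\}$ has (U) exactly when $\alpha\ge3$; see [Bl, RS1, Re].

I know of no earlier geometric condition that is both necessary and sufficient, either for discrete $E$ or for simply connected $M$.

### New results

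Dyadic squares are half-open. We write $\ell_Q$ for the side of $Q$, and $\lambda Q$ for the closed concentric square of side $\lambda\ell_Q$. For $\ell>0$, $0<\tau\le1$ and compact $F$, put
$$k_{\ell,\tau}(x)=\min\Big\{\log^+\frac{\ell}{|x|},\ \log\frac1\tau\Big\},\qquad W_{\ell,\tau}(F)=\min_\nu\iint k_{\ell,\tau}(x-y)\,d\nu(x)\,d\nu(y).$$
The minimum is over probability measures on $F$, and $W_{\ell,\tau}(\emptyset)=\infty$.

Let $A\ge3$. A pair $(Q,\tau)$, with $Q$ dyadic and $0<\tau\le1$, is **$A$-thick** if
$$\operatorname{diam}(E\cap AQ)\ge \ell_Q/A\qquad\text{and}\qquad W_{\ell_Q,\tau}(E\cap AQ)\le A.$$
Informally, the $\tau\ell_Q$-neighbourhood of $E$ has capacity comparable to $\ell_Q$ near $Q$. Thickness persists when $\tau$ or $A$ increases.

Let $D\subset M$ be a closed disc. An **$A$-barrier** for $D$ is a finite family of $A$-thick pairs $(Q,\tau_Q)$, with distinct squares, such that
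$$\sum_{Q\cap\gamma\ne\emptyset}\tau_Q\ge1$$
for every curve $\gamma$ in $\mathbb C$ that starts in $D$ and tends to $\infty$. The curve may meet $E$. The **cost** of the barrier is $\sum\tau_Q^2\ell_Q^2$. Let $\operatorname{Mod}_A(D)\in[0,\infty]$ be the infimum of the costs.

**Theorem 1.** There is an absolute constant $A_0$ such that the following are equivalent.

(a) $M$ has property (U).

(b) $\operatorname{Mod}_A(D)=0$ for some $A\ge3$ and some closed disc $D\subset M$.

(c) $\operatorname{Mod}_{A_0}(D)=0$ for every closed disc $D\subset M$.

The remaining theorems evaluate this criterion.

**Theorem 2.**

(i) Let $d_j^2$ be the mean of $(1+\delta)^2$ over $\Delta_j=[-2^j,2^j)^2$. If $\sum_{j\ge1}1/(jd_j^2)=\infty$, then (U) holds.

(ii) Let $h:[0,\infty)\to[1,\infty)$ be nondecreasing. Property (U) holds for every discrete $E$ satisfying $\delta(z)\le h(|z|)$ if and only if
$$\int_2^\infty\frac{dr}{r\,h(r)^2\log r}=\infty .$$
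If the integral converges, then (U) fails for every $E$ whose distinct points satisfy $|a-b|\ge c\,h(\min\{|a|,|b|\})$ for some $c>0$.

(iii) If $E$ is a translation-invariant random discrete set with $\mathbb E\,\delta(0)^2<\infty$, for example a Poisson process, then (U) holds almost surely.

The Luo–Marković theorem is the case of constant $h$. Gaps of size $(\log\log|z|)^\alpha$ guarantee (U) exactly when $\alpha\le1/2$.

**Theorem 3.** Suppose that $\operatorname{cap}(E\cap\overline B(a,r))\ge cr$ for some $c>0$ and all $a\in E$, $r>0$, where cap is logarithmic capacity. This holds for every simply connected $M$. Fix a closed disc $D\subset M$. Then (U) holds if and only if
$$\inf_\eta\int_M\delta^2|\nabla\eta|^2=0,$$
where $\eta:\mathbb C\to[0,1]$ ranges over compactly supported Lipschitz functions equal to $1$ on $D$.

**Theorem 4.** Property (U) is invariant under bi-Lipschitz homeomorphisms of $\mathbb C$.

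*Remark.* The logarithm in Theorem 2 reflects the estimate $\int_{|z|<1/2}(|f|-\operatorname{Re}f)\asymp\varepsilon^2\log(1/\varepsilon)$ for $f=1+\varepsilon/(2z)$. Lemma 6 in the arXiv version of [LM] states the bound $C\varepsilon^2$, which omits this factor. We use no result of [LM] or [Ma], so Theorem 2 also proves their unique extremality theorems independently.

*Sources of ideas.* The modulus is modelled on the combinatorial extremal length of Cannon and He–Schramm. Lemma 1 is a Hahn–Banach argument of the kind used in [BLMM]. Lemma 2 is related to the Hardy inequalities of Ancona and Lewis and to the capacitary Hardy inequality of [CXYYZ]. Its proof uses the Kolmogorov–Seliverstov $TT^*$ device. Section 5 uses the parity argument from Sperner's lemma and the game of Hex.

Integrals with no indicated measure are area integrals. Constants in §3 may depend on $A$. Those in §§4–5 are absolute.

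## 2. Preliminaries

Let $\mathcal A$ be the space of integrable holomorphic functions on $M$. Elements of $\mathcal A$ and of $L^\infty(M)$ are extended by zero to $\mathbb C$. We use one result from Teichmüller theory.

**Equivalence theorem [BLMM].** A quasiconformal map of $M$ with Beltrami coefficient $\kappa$ is uniquely extremal if and only if $\kappa$ is the only $\beta\in L^\infty(M)$ such that $\|\beta\|_\infty\le\|\kappa\|_\infty$ and $\int\beta\phi=\int\kappa\phi$ for all $\phi\in\mathcal A$.

For constant $\kappa\neq0$, write $\beta=\kappa(1-\mu)$. Then (U) says that the set
$$\mathcal N=\Big\{\mu\in L^\infty(M):\ |\mu|^2\le2\operatorname{Re}\mu,\ \ \int\mu\phi=0\text{ for all }\phi\in\mathcal A\Big\}$$
equals $\{0\}$.

For $\phi\in\mathcal A$ put
$$e=|\phi|-\operatorname{Re}\phi,\qquad \sigma(\phi)=\int e,\qquad f=\sqrt{1+\phi}\quad(\operatorname{Re}f\ge0).$$
The function $e$ is subharmonic on $M$. Where $e<2$ we have $\operatorname{Re}\phi>-1$, so $f$ is holomorphic on $M\cap\{e<2\}$. Moreover,
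$$2(\operatorname{Im}f)^2=|1+\phi|-\operatorname{Re}(1+\phi)\le e,\qquad |f-1|^2\le|f-1||f+1|=|\phi|.\tag{1}$$

**Lemma 1.** Suppose that every $\mu\in\mathcal N$ vanishes a.e. on a closed disc $D\subset M$. Then there are $\phi_n\in\mathcal A$ with $\sigma(\phi_n)\to0$ and $\phi_n\to1$ locally uniformly in $M$.

*Proof.* Suppose that $c\operatorname{Re}\int_D\phi\le\sigma(\phi)$ for some $c\in(0,1]$ and all $\phi\in\mathcal A$. Then the functional $\phi\mapsto\int(1+c1_D)\phi$ has norm at most $1$. By Hahn–Banach it is represented by some $\beta$ with $|\beta|\le1$. The function $\mu=(1-\beta+c1_D)/2$ annihilates $\mathcal A$, and
$$|\mu|^2\le\tfrac12|1-\beta|^2+\tfrac12c^21_D\le2\operatorname{Re}\mu.$$
So $\mu\in\mathcal N$. But $\operatorname{Re}\mu\ge c/2$ on $D$, a contradiction.

Hence, by the mean value property, there are $\phi_n$ with $\sigma(\phi_n)\to0$ and $\operatorname{Re}\phi_n(z_0)=1$ at the centre $z_0$ of $D$. By subharmonicity, $e_n\to0$ locally uniformly. In particular $\phi_n(z_0)\to1$. On each relatively compact subdomain containing $z_0$, the functions $f_n$ are eventually holomorphic, and $\operatorname{Im}f_n\to0$ uniformly by (1). Thus $f_n\to\sqrt2$ locally uniformly. ∎

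We need three elementary facts about $k=k_{\ell,\tau}$ and $W=W_{\ell,\tau}$.

**(K1)** If $\max\{|y|,\tau\ell\}\le2\max\{|x|,\tau\ell\}$, then $k(x)\le k(y)+\log2$.

**(K2)** A minimizing measure $\nu$ for $F$ satisfies $k*\nu\ge W(F)$ on $F$.

To see this, differentiate the energy of $(1-t)\nu+t\delta_x$ at $t=0$, where $\delta_x$ is the point mass at $x\in F$.

**(K3)** If $W(F)\le a$, then $F$ carries a probability measure $\omega$ with $k*\omega\le4a+1$ on $\mathbb C$.

Indeed, let $\nu$ be minimizing. The compact set $F'=F\cap\{k*\nu\le2a\}$ has $\nu(F')\ge1/2$. The normalized restriction $\omega$ of $\nu$ to $F'$ has potential at most $4a$ on $F'$. If $z'\in F'$ is nearest to $z$, then $|z'-y|\le2|z-y|$ for all $y\in F'$. Now apply (K1).

## 3. Cheap barriers force uniqueness

**Proposition 1.** For every $\mu\in\mathcal N$ we have $\int_D|\mu|^2\le C\operatorname{Mod}_A(D)$.

Fix $\mu\in\mathcal N$, and note that $|\mu|\le2$. For distinct $a,b\in E$, consider the standard potential
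$$v(z)=-\frac{(z-a)(z-b)}{\pi}\int\frac{\mu(\zeta)}{(\zeta-a)(\zeta-b)(\zeta-z)} .$$
It is continuous, belongs to $W^{1,2}_{\rm loc}$, satisfies $\bar\partial v=\mu$, and obeys the classical estimate
$$|v(z)|\le C|z-a|\Big(1+\Big|\log\frac{|z-a|}{|b-a|}\Big|\Big).$$
For $z\in E\setminus\{a,b\}$ the kernel belongs to $\mathcal A$, so $v=0$ on $E$. The function $v$ does not depend on $a,b$: the difference of two such potentials is entire, is $O(|z|\log|z|)$, and has two zeros.

If $(Q,\tau)$ is $A$-thick and $a\in E\cap AQ$, we may choose $b\in E\cap AQ$ with $|a-b|\ge\ell_Q/(2A)$. Therefore
$$|v(z)|\le C\sqrt{\ell_Q|z-a|}\qquad(a\in E\cap AQ,\ |z-a|\le2A\ell_Q).\tag{2}$$
In particular, $|v|\le C\ell_Q$ on $3Q$.

Let $\eta:\mathbb C\to[0,1]$ be Lipschitz with compact support. Put $w=\eta v$ and $X=\int\eta^2|\mu|^2$. Integration by parts gives
$$X\le2\operatorname{Re}\int\eta^2\bar\partial v\le2\int|w||\nabla\eta|,\qquad \int|\nabla w|^2=4\int|\bar\partial w|^2\le8X+2\int|v|^2|\nabla\eta|^2.\tag{3}$$

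**Lemma 2 (Hardy inequality).** For every finite family of $A$-thick pairs $(Q,\tau_Q)$ with distinct squares,
$$\sum_Q\ell_Q^{-2}\int_{3Q}|w|^2\le C\int|\nabla w|^2+C\sum_Q\tau_Q^2\ell_Q^2 .$$

*Proof.* Here $Q,Q'$ range over the family and $R$ ranges over all dyadic squares.

*Step 1: a square function.* Let $\varphi$ be a smooth radial probability density supported in the unit disc. Let $w_\ell$ be the convolution of $w$ with $\ell^{-2}\varphi(\cdot/\ell)$, and put $a_R=\sup_R|w_{\ell_R}-w_{\ell_R/2}|$. The Sobolev inequality $\sup_R|F|^2\le C\sum_{i=0}^2\ell_R^{2i-2}\int_R|\nabla^iF|^2$ and Plancherel's theorem give
$$\sum_Ra_R^2\le C\int\sum_{\ell\in2^{\mathbb Z}}\ell^{-2}(1+\ell|\xi|)^4\,|\hat\varphi(\ell\xi)-\hat\varphi(\ell\xi/2)|^2\,|\hat w(\xi)|^2\le C\int|\nabla w|^2.$$
The last inequality holds because $\hat\varphi(\xi)-\hat\varphi(\xi/2)$ is $O(|\xi|^2)$ at $0$ and decreases rapidly at infinity.

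*Step 2: a bounded matrix.* Since $k_{\ell,\tau^2}\le2k_{\ell,\tau}$, (K3) gives probability measures $\omega_Q$ on $E\cap AQ$ with $k_{\ell_Q,\tau_Q^2}*\omega_Q\le C$. Define
$$T(Q,R)=\omega_Q(R)\quad\text{if }\tau_Q^2\ell_Q\le\ell_R\le\ell_Q,$$
and $T(Q,R)=0$ otherwise. This matrix has finitely many nonzero entries. We claim that its $\ell^2$ operator norm is at most $C$.

Counting the dyadic squares that contain two given points shows that, for every $x$,
$$\sum_{R\ni x}T(Q',R)\le C\big(1+k_{\ell_{Q'},\tau_{Q'}^2}*\omega_{Q'}(x)\big)\le C.\tag{4}$$
Put $N(R,Q')=1$ if $\ell_R=\ell_{Q'}$ and $R$ meets $AQ'$, and $N(R,Q')=0$ otherwise. The row and column sums of $N$ are bounded, so $\|N\|\le C$. The sum in (4) vanishes unless $x$ lies in a square $R$ with $N(R,Q')=1$.

Suppose $\ell_{Q'}\le\ell_Q$. If $\ell_{Q'}<\tau_Q^2\ell_Q$, then $TT^*(Q,Q')=0$. Otherwise, integrating (4) against $\omega_Q$ gives $TT^*(Q,Q')\le C\,(TN)(Q,Q')$. Hence, entry by entry,
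$$0\le TT^*\le C\big(TN+(TN)^*\big).$$
So $\|T\|^2\le C\|T\|$, which proves the claim.

*Step 3: conclusion.* Put $\beta_Q=\int|w_{\ell_Q}|\,d\omega_Q$. Let $\ell'$ be the largest dyadic number smaller than $\tau_Q^2\ell_Q$. By (2), $|w_{\ell'}|\le C\tau_Q\ell_Q$ on $E\cap AQ$. Telescoping from $\ell_Q$ to $\ell'$ gives $\beta_Q\le(Ta)_Q+C\tau_Q\ell_Q$. By Steps 1 and 2,
$$\sum\beta_Q^2\le C\int|\nabla w|^2+C\sum\tau_Q^2\ell_Q^2.$$

Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|\nabla w|$. The Poincaré inequality, applied on a sequence of discs shrinking to $x$, gives $|w(x)-w_{\ell_Q}(y)|\le C\ell_Q\mathcal M(x)$ for $x\in3Q$ and $y\in AQ$. Thus, for $x\in3Q$,
$$|w(x)|\le2\beta_Q\qquad\text{or}\qquad|w(x)|\le2C\ell_Q\mathcal M(x).$$
The first alternative contributes at most $36\sum\beta_Q^2$ to the sum in the lemma. For fixed $x$, only boundedly many squares of each size have $x\in3Q$. Summing a geometric series, the sum of $|w(x)|^2/\ell_Q^2$ over the squares satisfying the second alternative is at most $C\mathcal M(x)^2$. The maximal theorem finishes the proof. ∎

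*Proof of Proposition 1.* Take a barrier of cost $S$ and define
$$g=\sum_Q\frac{\tau_Q}{\ell_Q}1_{3Q},\qquad\eta(z)=\min\Big\{1,\ \inf_\gamma\int_\gamma g\,ds\Big\},$$
where $\gamma$ ranges over locally rectifiable curves from $z$ to $\infty$. Such a curve, if it meets $Q$, has length at least $\ell_Q$ in $3Q$. So $\eta=1$ on $D$. Also $\eta$ is Lipschitz, has compact support, and satisfies $|\nabla\eta|\le g$ a.e.

Suppose that a function $F\ge0$ satisfies $F\le C\ell_Q$ on $3Q$ for each square of the barrier. Summing a geometric series gives $Fg\le C\max_Q\tau_Q1_{3Q}$, and therefore
$$\int F^2|\nabla\eta|^2\le CS.\tag{5}$$
Taking $F=|v|$ and using (3), we get $\int|\nabla w|^2\le C(X+S)$. By (3), Cauchy–Schwarz and Lemma 2,
$$X\le2\sum_Q\frac{\tau_Q}{\ell_Q}\int_{3Q}|w|\le C\sqrt{S(X+S)}.$$
Hence $\int_D|\mu|^2\le X\le CS$. ∎

## 4. Making a vector field vanish where a potential is large

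For the converse we need to make a real vector field vanish near a set of small capacity without changing its curl.

**Lemma 3.** There is an absolute constant $L_0>0$ with the following property. Let $k=k_{1,\tau}$, and let $\nu\ge0$ be a compactly supported measure of mass at most $1$. Then there is an open set $\Omega$ of area at most $1/16$ such that the following holds.

For every continuous, compactly supported vector field $u_0\in W^{1,2}$ with $|u_0|\le1$ and $\operatorname{curl}u_0=0$ in $\Omega$, there is $u\in W^{1,2}$ such that:

1. $\operatorname{curl}u=\operatorname{curl}u_0$;
2. $\operatorname{supp}u$ lies within distance $1$ of $\operatorname{supp}u_0$;
3. $\|\nabla u\|_2\le\|\nabla u_0\|_2+C\big(1+\int k*\nu\,d\nu\big)^{1/2}$;
4. $u=0$ in a neighbourhood of $\{k*\nu\ge L_0\}$.

*Proof.* Put $r_j=10^{-j}$, and choose $n\ge0$ with $r_{n+1}<\tau\le r_n$. Using open discs, define
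$$m_j(z)=\nu(B(z,r_j)),\qquad H=\sum_{j=0}^nm_j,\qquad\Omega=\{H>64\}.$$
The function $H$ is lower semicontinuous and $\int H<4$. So $\Omega$ is open and has area at most $1/16$. Also $H\ge(k*\nu)/\log10$.

*Construction.* For $1\le j\le n$ let $S_j=\{z:m_j(z)>m_{j-1}(z)/2\}$. No two points $z,z'\in S_j$ satisfy $2r_j\le|z-z'|\le9r_j$. Otherwise $m_j(z)+m_j(z')$ would be at most each of $m_{j-1}(z)$ and $m_{j-1}(z')$, although it exceeds their average.

Let $Y_j$ be a maximal subset of $S_j$ with mutual distances at least $2r_j$. It is finite, and the discs $B_y=B(y,4r_j)$, $y\in Y_j$, are disjoint.

We obtain $u_j$ from $u_{j-1}$ by changing it only in those discs $B_y$, $y\in Y_j$, that lie in $\Omega$. In such a disc write $u_{j-1}=\nabla\psi$ with $\psi(y)=0$. Put
$$G=\sup_{B_y}|u_{j-1}|,\qquad\theta=\min\{1,m_j(y)/G\},\qquad u_j=u_{j-1}-\theta\nabla(\chi\psi),$$
with $\theta=1$ if $G=0$. Here $\chi\in C_c^\infty(B_y)$ satisfies $0\le\chi\le1$, $\chi=1$ on $B(y,3r_j)$, and $|\nabla^i\chi|\le Cr_j^{-i}$ for $i=1,2$. Set $u=u_n$. Each step preserves continuity and the curl, which gives assertion 1.

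Since $0\le1-\theta\chi\le1$, $\theta|\nabla\psi|\le m_j(y)$ and $\theta|\psi|\le4r_jm_j(y)$, we have on $B_y$
$$|u_j|\le|u_{j-1}|+Cm_j(y),\qquad|\nabla u_j|\le|\nabla u_{j-1}|+Cm_j(y)/r_j.\tag{6}$$

*Support.* If $u_{j-1}=0$ on $B(z,\rho)$, then $u_j=0$ on $B(z,\rho-8r_j)$. Consequently,
$$u_j=0\text{ on }B(z,r_j)\quad\Longrightarrow\quad u=0\text{ on }B(z,r_j/9).\tag{7}$$
The case $j=0$ gives assertion 2.

*Energy.* For $x\in B_y$ we have $m_j(y)\le m_{j-1}(x)$. So (6) gives $|\nabla u|\le|\nabla u_0|+C\sum_{j<n}m_j/r_j$. For $i\ge j$, Fubini's theorem gives
$$\int\frac{m_im_j}{r_ir_j}\le\pi\frac{r_i}{r_j}\,(\nu\times\nu)\{(x,y):|x-y|<2r_j\}.$$
The number of $j\in[0,n)$ with $|x-y|<2r_j$ is at most $C(1+k(x-y))$. Summing over $i$ and $j$ proves assertion 3.

*Vanishing.* Fix $z$ and put $g_j=\sup_{B(z,r_j)}|u_j|$, so that $g_0\le1$.

Suppose $z\notin S_j$. Any $B_y$ meeting $B(z,r_j)$ has $m_j(y)\le m_{j-1}(z)\le2(m_{j-1}(z)-m_j(z))$. By (6),
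$$g_j\le g_{j-1}+C\big(m_{j-1}(z)-m_j(z)\big).\tag{8}$$
These increments sum to at most $C$.

Suppose $z\in S_j$, and take $y\in Y_j$ with $|z-y|<2r_j$. Then $B(z,r_j)\subset B(y,3r_j)$ and $B_y\subset B(z,r_{j-1})$. Also $m_j(y)>m_{j-1}(y)/2\ge m_j(z)/2$. If $B_y\not\subset\Omega$, then $g_j\le g_{j-1}$. If $B_y\subset\Omega$, then
$$g_j\le(1-\theta)G\le\big(g_{j-1}-m_j(z)/2\big)^+.\tag{9}$$

Now assume that $H(z)>66$ and that no $g_j$ vanishes. Let $j_0$ be the first index with $\sum_{j=1}^{j_0}m_j(z)>64$. For $x\in B(z,r_{j_0})$ and $1\le j\le j_0$ we have $m_{j-1}(x)\ge m_j(z)$. So $B(z,r_{j_0})\subset\Omega$, and (9) applies whenever $j>j_0$ and $z\in S_j$. Adding the inequalities for $g_j-g_{j-1}$ gives
$$\sum_{j>j_0,\ z\in S_j}m_j(z)\le C.$$
We also have $\sum_{j\le j_0}m_j(z)\le66$ and $\sum_{j:\,z\notin S_j}m_j(z)\le\sum_j(m_{j-1}(z)-m_j(z))\le1$. Thus $H(z)$ is bounded by an absolute constant.

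So if $L_0$ is large and $k*\nu(z)\ge L_0$, then some $g_j$ vanishes. Assertion 4 follows from (7). ∎

## 5. Uniqueness produces cheap barriers

Fix $\phi\in\mathcal A$, with $e$ and $f$ as in §2, and put $P=\operatorname{Re}f$. By (1), $P-1\in L^2(\mathbb C)$. For each dyadic $Q$ choose a median $p_Q$ of $P$ on $Q$. For every real $b$,
$$|P-b|\ge|p_Q-b|\quad\text{on at least half of }Q.\tag{10}$$

Call two dyadic squares *neighbours* if their closures meet and their sides have ratio $1/2$, $1$ or $2$. A square is its own neighbour, and all neighbours of $Q$ lie in $5Q$. Put
$$\operatorname{osc}Q=\max\{|p_Q-p_R|:R\text{ a neighbour of }Q\},\qquad W_Q(\tau)=W_{\ell_Q,\tau}(E\cap12Q).$$
When $E\cap12Q\neq\emptyset$, the function $W_Q$ is continuous and nonincreasing on $(0,1]$.

### A local estimate

**Lemma 4.** There are absolute constants $L\ge10$ and $c>0$ with the following property. Suppose that $0<\tau\le\min\{1,\operatorname{osc}Q\}$ and $W_Q(\tau)\ge L$. Let $\mathcal B$ be a finite, possibly empty, family of closed discs $B$ whose radii $r_B<\ell_Q$ satisfy
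$$W_{\ell_Q,\tau}(B\cap E\cap12Q)\le6\log(\ell_Q/r_B).$$
Then $\int_Ue\ge c\tau^2\ell_Q^2$, where $U=10Q\setminus\bigcup\mathcal B$.

*Proof.* Rescale so that $\ell_Q=1$, and write $k=k_{1,\tau}$. Let $Z=(E\cap12Q)\cup\bigcup\mathcal B$, and let $K$ be the closed $\tau$-neighbourhood of $Z$.

*Step 1: a measure with large potential on $K$.* We find a measure $\nu'$ of mass at most $1$ and energy at most $L$ with $k*\nu'\ge L_0$ on $K$. If $E\cap12Q$ is empty, then so is $K$, and we take $\nu'=0$. Otherwise let $\nu$ be minimizing for $W=W_Q(\tau)$.

Let $x\in B\in\mathcal B$ and $r=r_B$. By (K3), the set $B\cap E\cap12Q$ carries a probability measure $\omega$ with
$$k*\omega\le\min\{24\log(1/r)+1,\ \log(1/\tau)\}.$$
We claim that $k*\omega(y)\le24k(y-x)+35$ for all $y$. If $|y-x|\ge4r$, this follows from (K1). If $|y-x|<4r$, it follows from $k(y-x)\ge\min\{\log(1/r),\log(1/\tau)\}-\log4$. By (K2),
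$$W\le\int k*\nu\,d\omega=\int k*\omega\,d\nu\le24\,k*\nu(x)+35.$$
By (K2), the resulting lower bound for $k*\nu$ also holds on $E\cap12Q$, and thus on all of $Z$. By (K1), $k*\nu\ge(W-35)/24-\log2$ on $K$. Fix $L\ge25L_0$ so large that this is at least $W/25$ whenever $W\ge L$. Then $\nu'=(L/W)\nu$ has the required properties.

*Step 2: holomorphy of $f$.* We may assume that $\int_Ue\le\tau^2$. Put $V=\operatorname{int}(8Q)\setminus K$. For $x\in V$ we have $B(x,\tau)\subset U\cap M$, so $e(x)\le1/\pi$ by subharmonicity. Hence $f$ is holomorphic on $V$.

*Step 3: duality.* Let $\Omega$ be the set given by Lemma 3 for $\nu'$, and put $G=5Q\setminus\Omega$. Let $g$ be real, with $|g|\le1_G$ and $\int g=0$.

By Bogovskiĭ's theorem [Bo], a function of mean zero in $L^4$ of a square is the divergence of a field in $W_0^{1,4}$ of that square, with a norm bound. Rotating the values of this field by a right angle and using Morrey's inequality, we get a continuous $u_0$ supported in $5Q$ with
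$$\operatorname{curl}u_0=g,\qquad\|u_0\|_\infty+\|\nabla u_0\|_2\le C.$$
Apply Lemma 3 to $u_0/C$ and multiply the result by $C$. We obtain a field $u$ with compact support in $V$, with $\operatorname{curl}u=g$ and $\|\nabla u\|_2\le C$. The Cauchy–Riemann equations and (1) give
$$\Big|\int Pg\Big|=\Big|\int_V\operatorname{Im}f\,\operatorname{div}u\Big|\le C\Big(\int_Ue\Big)^{1/2}.$$
By duality, some real $b$ satisfies $\int_G|P-b|\le C(\int_Ue)^{1/2}$.

A neighbour $R$ of $Q$ has area at least $1/4$, while $\Omega$ has area at most $1/16$. So (10) gives $|p_R-b|\le16\int_G|P-b|$. Hence $\tau\le\operatorname{osc}Q\le C(\int_Ue)^{1/2}$. ∎

### Summation over all scales

Set $A_0=2e^L$ and $\tau_0=e^{-2L}$. Then:
$$\text{if }\tau\le\tau_0\text{ and }W_Q(\tau)\le L,\text{ then }(R,\tau)\text{ is }A_0\text{-thick for every neighbour }R\text{ of }Q.\tag{11}$$
Indeed, $12Q\subset A_0R$ and $k_{\ell_R,\tau}\le k_{\ell_Q,\tau}+\log2$. Moreover, since $\log(1/\tau)>L$, the bound $W_Q(\tau)\le L$ forces $\operatorname{diam}(E\cap12Q)\ge e^{-L}\ell_Q\ge\ell_R/A_0$.

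Call $(Q,\tau)$ **critical** if it is $A_0$-thick, $W_Q(\tau)\ge L$, and $\tau\le\operatorname{osc}Q$.

**Lemma 5.** Every finite family of critical pairs $(Q,\tau_Q)$ with distinct squares satisfies $\sum\tau_Q^2\ell_Q^2\le C\sigma(\phi)$.

*Proof.* Define a strict partial order on the family: $R\prec Q$ if
$$\ell_R<\ell_Q,\qquad30R\subset30Q,\qquad\tau_R\ell_R^2\ge\tau_Q\ell_Q^2.$$
For fixed $R$ there are boundedly many $Q\succ R$ of each size, and they satisfy $\tau_Q\ell_Q\le(\ell_R/\ell_Q)\tau_R\ell_R$. Thus $\sum_{Q\succ R}\tau_Q^2\ell_Q^2\le C\tau_R^2\ell_R^2$. It therefore suffices to sum over the minimal elements, so we may assume that no two squares are comparable.

Put $\varepsilon=e^{-A_0}$ and
$$U_Q=10Q\setminus\bigcup\{10R:\ R\text{ in the family},\ \ell_R\le\varepsilon\ell_Q\}.$$
If $U_Q$ meets $U_R$, then $\varepsilon<\ell_R/\ell_Q<1/\varepsilon$. So the sets $U_Q$ have bounded overlap, and it suffices to prove that $\int_{U_Q}e\ge c\tau_Q^2\ell_Q^2$.

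Rescale so that $\ell_Q=1$. Let $R$ belong to the family, with $\ell_R\le\varepsilon$ and $10R\cap10Q\ne\emptyset$. Then $30R\subset A_0R\subset12Q$. Since $R\not\prec Q$, we have $\tau_R\ell_R^2<\tau_Q$. Hence
$$k_{1,\tau_Q}\le k_{\ell_R,\tau_R}+2\log(1/\ell_R).$$
The closed disc $B_R$ concentric with $R$ and of radius $\sqrt{\ell_R}$ contains $A_0R$. By thickness,
$$W_{1,\tau_Q}(B_R\cap E\cap12Q)\le A_0+2\log(1/\ell_R)\le6\log(1/\sqrt{\ell_R}).$$
Apply Lemma 4 to these discs. Since $10Q\setminus\bigcup B_R\subset U_Q$, the required bound follows. ∎

### Construction of the barrier

**Proposition 2.** Suppose that $\phi_n\in\mathcal A$, $\sigma(\phi_n)\to0$, and $\phi_n\to1$ locally uniformly in $M$. Then $\operatorname{Mod}_{A_0}(D)=0$ for every closed disc $D\subset M$.

*Proof.* Choose $\ell_0>0$ and a compact set $D'\subset M$ such that $5Q\subset D'$ whenever $Q$ meets $D$ and $\ell_Q\le\ell_0$. Take $\phi=\phi_n$, with $n$ so large that $P>1.3$ on $D'$.

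By (10), $\ell_Q^2(\operatorname{osc}Q)^2\le C\inf_b\int_{5Q}|P-b|^2$. Therefore
$$\sum_{\ell_Q=\ell}\ell^2(\operatorname{osc}Q)^2\le C\sup_{|y|\le8\ell}\|P(\cdot+y)-P\|_2^2.$$
The right side tends to $0$ with $\ell$. Fix a dyadic $\ell_*\le\ell_0$ for which it is at most $1/n$. Let
$$\mathcal F=\{Q:\ell_Q\ge\ell_*,\ p_Q\ge1.1\}.$$
This family is finite, by (10) and because $P-1\in L^2$.

*Step 1: the weights.* For a square with $\operatorname{osc}Q>0$, put $o_Q=\min\{\tau_0,\operatorname{osc}Q\}$. Call such a square *active* if $W_Q(o_Q)<L$, and *inactive* otherwise.

Suppose $Q$ is inactive and $R$ is an active neighbour. We claim that $(Q,\tau)$ or $(R,\tau)$ is critical for some $\tau\ge o_Q$. If $W_R(o_Q)\le L$, then $(Q,o_Q)$ is critical by (11). Otherwise $W_R(o_Q)>L>W_R(o_R)$, so $W_R(\tau)=L$ for some $\tau\in(o_Q,o_R)$. Then $(R,\tau)$ is critical by (11).

Select one such critical pair for every inactive $Q\in\mathcal F$ and every active neighbour $R\in\mathcal F$ of $Q$. Also select $(Q,o_Q)$ for every active $Q\in\mathcal F$ of side $\ell_*$; this pair is $A_0$-thick by (11). Let $\tau_Q$ be the largest weight selected for $Q$, or $0$ if none was selected. By Lemma 5 and the choice of $\ell_*$,
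$$\sum\tau_Q^2\ell_Q^2\le C\sigma(\phi_n)+1/n.\tag{12}$$

*Step 2: a chain for each level.* Let $\gamma$ be a curve from $D$ to $\infty$. Choose points $z_0,\dots,z_m$ on $\gamma$ such that $z_0\in D$, $|z_{i+1}-z_i|<\ell_*$, and $z_m$ lies in no square of $\mathcal F$. Choose $N$ so that $2^N\ell_*$ exceeds all side lengths in $\mathcal F$.

Triangulate the rectangle $[0,m]\times[0,N]$ by adding a diagonal to each unit cell. To the vertex $(i,j)$ assign the dyadic square of side $2^j\ell_*$ that contains $z_i$. Adjacent vertices receive neighbouring squares.

Fix $t\in(1.1,1.3)$. Colour a vertex red if its square has $p_Q\ge t$, and blue otherwise. The corner $(0,0)$ is red, while the top and right sides are blue. So the bottom side has an odd number of two-coloured edges, and the top and right sides have none. Each triangle has zero or two such edges. Following these edges from triangle to triangle pairs off the two-coloured boundary edges. By parity, some bottom edge is paired with an edge on the left side.

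The red endpoints along this path give a chain of successively neighbouring squares in $\mathcal F$, all meeting $\gamma$. Each square $Q$ of the chain has a neighbour with median below $t$, so
$$p_Q-\operatorname{osc}Q<t\le p_Q.\tag{13}$$
The first square has side $\ell_*$. The last contains $z_0$, and its side exceeds $\ell_0$ because it has a neighbour with median below $1.3$.

Either the first square is active, or the last is inactive, or some inactive square is followed by an active one. Thus (13) holds for a square in one of the following three families, which do not depend on $t$:

- $\mathcal G_1$: active squares in $\mathcal F$ of side $\ell_*$ that meet $\gamma$;
- $\mathcal G_2$: inactive squares that contain $z_0$ and have side greater than $\ell_0$;
- $\mathcal G_3$: inactive squares in $\mathcal F$ that meet $\gamma$ and have an active neighbour in $\mathcal F$ meeting $\gamma$.

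*Step 3: integration over levels.* A given $Q$ satisfies (13) for a set of $t\in(1.1,1.3)$ of measure at most $\min\{1,\operatorname{osc}Q\}\le o_Q/\tau_0$. Hence
$$\frac{\tau_0}5\le\sum_{Q\in\mathcal G_1\cup\mathcal G_2\cup\mathcal G_3}o_Q.$$
Each square has boundedly many neighbours. So by Step 1, the sum over $\mathcal G_1\cup\mathcal G_3$ is at most $C\sum_{Q\cap\gamma\ne\emptyset}\tau_Q$. For inactive $Q$, Lemma 4 with $\mathcal B=\emptyset$ gives $o_Q\le C\sigma(\phi_n)^{1/2}/\ell_Q$. So the sum over $\mathcal G_2$ is at most $C\sigma(\phi_n)^{1/2}/\ell_0$.

It follows that, for all large $n$ and every $\gamma$,
$$\sum_{Q\cap\gamma\ne\emptyset}\tau_Q\ge c_0,$$
where $c_0\in(0,1)$ is absolute. The nonzero weights $\min\{1,\tau_Q/c_0\}$ therefore form an $A_0$-barrier. By (12), its cost tends to $0$ as $n\to\infty$. ∎

**Proof of Theorem 1.** Consider the statement

$(*)$ there is a closed disc in $M$ on which every $\mu\in\mathcal N$ vanishes a.e.

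Clearly (a) implies $(*)$. By Proposition 1, (b) implies $(*)$. Lemma 1 and Proposition 2 show that $(*)$ implies (c). Trivially (c) implies (b). Finally, (c) and Proposition 1 give $\mathcal N=\{0\}$, which is (a). In particular, $(*)$ is also equivalent to (U). ∎

## 6. Applications

### Proof of Theorem 2(i)

Fix $D$. Discard the indices with $d_j^2>2^j$; the remaining series still diverges. Below, $j$ is a large remaining index.

Put $\rho=1+\delta$, and write $\rho_Q$ for its mean on $Q$. Call a dyadic square $Q\subset\Delta_j\setminus\Delta_{j-1}$ *good* if $\rho_Q\le\ell_Q/\sqrt j$. This ring consists of twelve dyadic squares of side $2^{j-1}$. They have $\rho_Q\le4d_j$, so they are good.

Starting from these, subdivide a square whenever all four of its children are good. The process stops because $\rho\ge1$. It yields a partition $\mathcal P_j$ of the ring into squares satisfying
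$$\frac{\ell_Q}{8\sqrt j}\le\rho_Q\le\frac{\ell_Q}{\sqrt j}.$$
In particular,
$$\sum_{Q\in\mathcal P_j}\ell_Q^4\le64j\int_{\Delta_j}\rho^2=256\,j\,4^jd_j^2.\tag{14}$$

Given a large integer $m$, choose a finite set $J$ of remaining indices $j\ge m$ such that $H=\sum_{j\in J}1/(jd_j^2)$ lies in $[m,m+1]$. Put
$$a_j=\frac{2}{Hjd_j^2},\qquad\tau_Q=a_j2^{-j}\ell_Q\quad(Q\in\mathcal P_j,\ j\in J).$$
Then $\sum a_j=2$, $\tau_Q\le1$, and $\log(1/\tau_Q)\le Cj$.

A curve from $D$ to $\infty$ crosses each ring, so the squares of $\mathcal P_j$ that it meets have total side length at least $2^{j-1}$. Its total weight is therefore at least $1$. By (14), the cost is at most $256\sum a_j^2jd_j^2=1024/H$.

It remains to check thickness. For $Q\in\mathcal P_j$, the set $G=\{x\in Q:\delta(x)\le2\ell_Q/\sqrt j\}$ has at least half the area of $Q$. Let $\Pi:G\to E$ be a Borel nearest-point map. For large $j$, its image lies in $3Q$ and has diameter at least $\ell_Q/2$. Let $\nu$ be the image under $\Pi$ of normalized area on $G$.

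If $|x-y|\ge8\ell_Q/\sqrt j$, then $|\Pi x-\Pi y|\ge|x-y|/2$. Such pairs contribute at most $C$ to the $k_{\ell_Q,\tau_Q}$-energy of $\nu$. The other pairs have probability at most $C/j$, and the kernel is at most $Cj$. So all pairs $(Q,\tau_Q)$ are $A$-thick with an absolute $A$. Letting $m\to\infty$ gives $\operatorname{Mod}_A(D)=0$. ∎

### Proof of Theorem 2(ii)

Put $h_j=h(2^j)$. The integral diverges exactly when $\sum1/(jh_j^2)$ does. If $\delta(z)\le h(|z|)$, then $d_j\le2h_{j+1}$, so divergence implies (U) by part (i).

Now suppose that the series converges and that $E$ satisfies the separation condition. Fix $A$ and a closed disc $D\subset M$ with centre $z_0$. Constants may now depend on these data. Take an $A$-barrier of cost $S$. Each $AQ$ contains two points of $E$, so all side lengths are at least some $c_1>0$. Let $q_Q$ be the probability that a uniformly random ray from $z_0$ meets $Q$. Then
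$$1\le\sum_Q\tau_Qq_Q.\tag{15}$$

Let $z_Q$ be the centre of $Q$. There are boundedly many squares of each size $\ell_Q\ge c_1$ with $|z_Q|\le\max\{4A\ell_Q,\,4+4|z_0|\}$. Their contribution to (15) is at most $\sqrt S\,(\sum\ell_Q^{-2})^{1/2}\le C\sqrt S$.

For any other square, define $j\ge1$ by $2^{j+1}\le|z_Q|<2^{j+2}$. Then $q_Q\le C2^{-j}\ell_Q$ and $AQ\subset\{|z|\ge2^j\}$. The set $E\cap AQ$ is $ch_j$-separated and has at least two points, so it has at most $C\ell_Q^2/h_j^2$ points. A probability measure on $N$ points has energy at least $N^{-1}\log(1/\tau_Q)$, from the diagonal terms alone. Thickness therefore gives
$$\ell_Q^2\ge c\,h_j^2\log(1/\tau_Q).$$

If $\tau_Q\ge2^{-j}$, then $\tau_Qq_Q\le C\tau_Q^2\ell_Q\le C\tau_Q^2\ell_Q^2$. These squares contribute at most $CS$.

If $\tau_Q<2^{-j}$, then $\ell_Q^2\ge c\,jh_j^2$. For given $j$ there are at most $C4^j/(jh_j^2)$ such squares. By Cauchy–Schwarz, they contribute in total at most
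$$C\sqrt S\Big(\sum_j\frac1{jh_j^2}\Big)^{1/2}.$$

Thus $1\le C(S+\sqrt S)$. So $\operatorname{Mod}_A(D)>0$, and (U) fails.

Finally, let $E$ be maximal subject to $|a-b|\ge h(\min\{|a|,|b|\})$ for distinct $a,b\in E$. It is discrete, and maximality gives $\delta(z)\le h(|z|)$. This is the required counterexample when the integral converges. ∎

### Proof of Theorem 2(iii)

Put $H_n=\sum_{j\le n}1/j$ and $X_n=H_n^{-1}\sum_{j\le n}d_j^2/j$. By translation invariance, $\mathbb EX_n=\mathbb E(1+\delta(0))^2<\infty$. By Fatou's lemma, $\liminf X_n<\infty$ almost surely. Cauchy–Schwarz gives $\sum_{j\le n}1/(jd_j^2)\ge H_n/X_n$. So the series diverges almost surely, and part (i) applies. ∎

### Proof of Theorem 3

If $M$ is simply connected, then $E\cap\overline B(a,r)$ contains a continuum of diameter at least $r$, so its capacity is at least $r/4$.

Suppose (U) holds. Take barriers whose costs $S$ tend to $0$, and let $\eta$ be the cutoff from the proof of Proposition 1. Since $\delta\le C\ell_Q$ on $3Q$ for every thick pair, (5) gives $\int\delta^2|\nabla\eta|^2\le CS$. So the infimum is zero.

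For the converse, decompose $M$ into dyadic Whitney squares, on which $\delta\asymp\ell_Q$. Let $a\in E$ be nearest to such a square $Q$. The equilibrium measure of $E\cap\overline B(a,\ell_Q/2)$ shows that $(Q,\tau)$ is $A$-thick for every $\tau$, with $A$ depending only on $c$.

Let $\mu\in\mathcal N$, and use the notation of §3. By (2), $|v|\le C\delta$. Applying Lemma 2 to finite sets of Whitney squares and letting the weights tend to $0$, we get
$$\int_M\frac{|w|^2}{\delta^2}\le C\int|\nabla w|^2.$$
With $S=\int_M\delta^2|\nabla\eta|^2$, (3) now yields $X\le C\sqrt{S(X+S)}$. Hence $\int_D|\mu|^2\le CS$. If the infimum is zero, then $(*)$ holds, and so does (U). ∎

**Example.** Let $M=\{x>0,\ |y|<b(x)\}$, where $b$ is continuous on $[0,\infty)$, positive on $(0,\infty)$, and Lipschitz on $[1,\infty)$. Then (U) holds if and only if $\int_2^\infty b^{-3}\,dx=\infty$.

To see this, take a small disc $D$ centred at $(2,0)$. Since $\delta\le b$, a cutoff that depends only on $x$ in $M$ has energy at most $2\int b^3\eta'^2\,dx$. This can be made arbitrarily small if $\int b^{-3}$ diverges. Conversely, for small $|t|$ the curves $y=tb(x)$, $x\ge2$, start in $D$, and $\delta\ge cb$ on them. Cauchy–Schwarz along each curve, followed by integration in $t$, gives $\int\delta^2|\nabla\eta|^2\ge c/\int_2^\infty b^{-3}\,dx$. The choice $b=x^{1/\alpha}$ recovers the classical threshold $\alpha=3$.

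### Proof of Theorem 4

Let $F$ be a bi-Lipschitz homeomorphism of $\mathbb C$, and take an $A$-barrier for $D$. Associate to each of its squares $Q$ the dyadic squares $R$ of the same size that meet $F(Q)$. This relation has bounded multiplicity in both directions. Pushing measures forward by $F$ shows that $(R,\tau_Q)$ is $A'$-thick for $F(E)$, with $A'$ depending only on $A$ and $F$.

Give $R$ the weight $\min\{1,\sum\tau_Q\}$, where the sum is over the squares $Q$ associated with $R$. These weights form an $A'$-barrier for any closed disc in $F(D)$, and the cost grows by at most a bounded factor. Theorem 1, applied with $F$ and with $F^{-1}$, finishes the proof. ∎
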